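\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage{tikz-cd}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{question}{Question}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\car}{M_{2^\infty}}
\newcommand{\ca}{\mathrm{C}^*}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\la}{\lambda}
\newcommand{\ncl}[1]{\langle\!\langle #1 \rangle\!\rangle}

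\begin{document}

\title{Quasidiagonality and maximal tensor products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification.} 46L05, 46L06, 22D55, 20F67}
\thanks{{\it Key words and phrases:} Quasidiagonality, maximal tensor product, exactness, CAR algebra, property (T).}

\begin{abstract}
We give a negative answer to N.P.~Brown's question of whether the maximal tensor product of two quasidiagonal C*-algebras is quasidiagonal.
There is a simple unital C*-subalgebra $A$ of the CAR algebra, with a unique tracial state, such that $A \omax A$ contains the Cuntz algebra $\Ot$.
Thus $A \omax A$ is not even finite.
More generally, every full crossed product of a separable exact C*-algebra by an arbitrary countable group embeds in $A \omax A$ for some $A$ of this kind.
The same holds with residually finite-dimensional subalgebras of AF algebras in place of simple ones.
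We also characterise the stably finite C*-algebras whose maximal tensor product with every unital subalgebra of the CAR algebra is finite.
Among von Neumann algebras these are exactly the nuclear ones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Framework}

A C*-algebra is \emph{quasidiagonal} if it admits a net of completely positive contractions into matrix algebras that is asymptotically multiplicative and asymptotically isometric.
Examples include the residually finite-dimensional (RFD) C*-algebras and the subalgebras of AF algebras.
Voiculescu \cite{Voi91} proved that quasidiagonality is a homotopy invariant, so every cone is also an example.
The basic obstruction is that a quasidiagonal C*-algebra is stably finite.

The minimal tensor product of two quasidiagonal C*-algebras is quasidiagonal \cite{Had87}, as one sees by tensoring the approximating maps.
Such product maps cannot detect any larger C*-norm.
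This leads to the following question, which is recorded in Brown's survey \cite[Section 7]{Bro04}.

\begin{question}\label{Q:main}
If $A$ and $B$ are quasidiagonal C*-algebras, is $A \omax B$ quasidiagonal?
\end{question}

The answer is positive if one factor is nuclear.
It is also positive for the best known test case: $\ca(\bF_2) \omax \ca(\bF_2)$ is quasidiagonal by a homotopy argument, see \cite[Section 7.4]{BO08}.
This is so even though that C*-algebra is not RFD, by Kirchberg's work \cite{Kir93} and the negative solution of the Connes embedding problem \cite{JNVWY20}.

We show that the answer is negative in general.
It remains negative when both factors are simple, monotracial and contained in the CAR algebra $\car$, and when the conclusion is weakened to finiteness.

\subsection{Reduction of the problem to the kernel}

Write
\[
\I(A,B) := \ker (A \omax B \to A \otimes_{\min} B).
\]
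If $A$ and $B$ are unital and quasidiagonal and $v \in A \omax B$ is an isometry, then $1 - vv^*$ is a projection in $\I(A,B)$.
Projections in such kernels are known from the work of Skandalis \cite{Ska88}: if $\Gamma$ is an infinite group with property (T), then the Kazhdan projection gives one in $\I(\ca_r(\Gamma), \ca_r(\Gamma))$.
Property (T) has also served as an obstruction to quasidiagonality, in Wassermann's examples \cite{Was91}; see also Ozawa's recent work on the hyperfinite II$_1$ factor \cite{Oza26}.

However $\ca_r(\Gamma)$ is not quasidiagonal, and the usual remedy of passing to a cone does not help.
If $A$ is a unitised cone, then $A \omax B$ is homotopy equivalent to $B$, and so it is quasidiagonal whenever $B$ is.
We need a way to make a C*-algebra quasidiagonal that leaves the kernel unchanged.
Our observation is that
\[
\I(E,B) \simeq \I(E/J, B)
\]
whenever $J$ is a nuclear ideal in an exact C*-algebra $E$.
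Kirchberg \cite{Kir95} proved that every separable exact C*-algebra has the form $E/J$ with $E \subseteq \car$ and $J$ an AF ideal.
Hence everything that occurs in the kernel for separable exact factors already occurs for subalgebras of $\car$.
It occurs there as a subalgebra and not just as a subquotient, which matters because quasidiagonality does not pass to quotients.

\subsection{Main results}

Our first result answers Question~\ref{Q:main}.

\begin{thmintro}[Theorem~\ref{T:main}]
There is a simple unital C*-subalgebra $A$ of $\car$ with a unique tracial state such that $A \omax A$ contains a copy of $\Ot$.
In particular $A \omax A$ is not finite, and hence it is not quasidiagonal.
The same conclusions hold for some unital RFD C*-subalgebra of an AF algebra.
\end{thmintro}

Thus the maximal tensor product also fails to preserve AF embeddability, stable finiteness, the existence of a faithful trace, and the MF property of \cite{BK97}, even for simple exact factors.

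The second result shows how large these tensor products can be.

\begin{thmintro}[Theorem~\ref{T:crossed}]
Let $Q$ be a countable group that acts on a separable exact C*-algebra $C$.
Then there is a simple unital C*-subalgebra $A$ of $\car$ with a unique tracial state such that the full crossed product $C \rtimes Q$ embeds in $A \omax A$.
The same conclusion holds for some unital RFD C*-subalgebra of an AF algebra.
\end{thmintro}

The group $Q$ is not assumed to be exact, so every separable full group C*-algebra of a discrete group is covered.
Consequently the maximal tensor product destroys two much weaker approximation properties that all separable exact C*-algebras have.
Roydor \cite{Roy26} showed that $\ca(\SL_3(\bZ))$ does not embed locally in $\ca(\bF_\infty)$, and \cite{OAI26} gives a separable full group C*-algebra that does not embed in an ultrapower of $\Ot$.
Both failures therefore occur for $A \omax A$ with $A \subseteq \car$ simple.
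Neither of these papers is used in our proofs.

To handle arbitrary $Q$ we write it as the quotient of an \emph{exact} group by an infinite normal subgroup with property (T).
For finitely presented $Q$ this is the Rips construction of Ollivier--Wise \cite{OW07} and Belegradek--Osin \cite{BeO08}.
We follow the argument of \cite{BeO08} after a preliminary HNN extension that absorbs infinitely many relations.
Compare \cite{CIOS23}, where relatively hyperbolic Rips constructions are also applied to arbitrary countable groups.

Finally we fix one of the two factors, which need not be exact or separable.

\begin{thmintro}[Theorem~\ref{T:criterion} and Corollary~\ref{C:vn}]
Let $B$ be a unital stably finite C*-algebra.
Then $A \omax B$ is finite for every unital C*-subalgebra $A$ of $\car$ if and only if $\I(R,B)$ has no non-zero projections for every separable exact C*-algebra $R$.

Moreover, for the C*-algebra $A$ of Theorem A and a von Neumann algebra $M$, the C*-algebra $A \omax M$ is quasidiagonal if and only if it is finite, if and only if $M$ is nuclear.
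\end{thmintro}

\subsection{Contents}

Section~\ref{S:kernel} proves that the kernel is unchanged by nuclear ideals.
Section~\ref{S:car} realises all kernels of separable exact C*-algebras by subalgebras of $\car$.
Section~\ref{S:kazhdan} contains the counterexample, Section~\ref{S:rips} the Rips construction and Theorem B, and Section~\ref{S:beyond} the proof of Theorem C.

\section{The kernel of the canonical quotient map}\label{S:kernel}

\subsection{Notation}

The symbol $\otimes$ denotes the minimal tensor product, and $\I(A,B)$ is the kernel of the canonical map $A \omax B \to A \otimes B$.
The flip gives $\I(A,B) \simeq \I(B,A)$.
Embeddings are injective $*$-homomorphisms and are not assumed to be unital, whereas a \emph{unital C*-subalgebra} contains the unit of the ambient algebra.
Groups are discrete.

A unital C*-algebra is \emph{finite} if each of its isometries is a unitary.
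If it contains a copy of $\Ot$ with unit $p$ and generators $s_1, s_2$, then $s_1 + 1 - p$ is a non-unitary isometry, so it is not finite.

We use the following standard facts, all of which can be found in \cite{BO08}.
\begin{itemize}
\item[(F1)] The tensor product of two completely positive contractions extends to a completely positive contraction between the maximal tensor products (Theorem 3.5.3).
\item[(F2)] If $J$ is an ideal in $E$, then $0 \to J \omax B \to E \omax B \to (E/J) \omax B \to 0$ is exact for every $B$ (Proposition 3.7.1).
\item[(F3)] If $J$ is an ideal in an exact C*-algebra $E$, then $0 \to J \otimes B \to E \otimes B \to (E/J) \otimes B \to 0$ is exact for every $B$.
This is because exact C*-algebras are locally reflexive, by a theorem of Kirchberg (Chapter 9).
\item[(F4)] Exactness is preserved by subalgebras, unitisations, finite direct sums, minimal tensor products, and reduced crossed products by exact groups.
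Nuclearity is preserved by extensions (Chapter 10).
\item[(F5)] AF algebras and RFD C*-algebras are quasidiagonal.
Quasidiagonality passes to subalgebras and minimal tensor products, and it implies stable finiteness (Chapter 7).
\end{itemize}

\subsection{Retracts and nuclear ideals}

We call a C*-subalgebra $A_0 \subseteq A$ a \emph{retract} if some completely positive contraction $A \to A_0$ is the identity on $A_0$.
Direct summands are retracts.

\begin{lemma}\label{L:retract}
Let $A_0 \subseteq A$ and $B_0 \subseteq B$ be retracts.
Then the canonical map $A_0 \omax B_0 \to A \omax B$ is injective and takes $\I(A_0, B_0)$ into $\I(A,B)$.
\end{lemma}

\begin{proof}
By (F1) the tensor product of the two retractions is a left inverse of the canonical map.
The composition $A_0 \omax B_0 \to A \omax B \to A \otimes B$ factors through $A_0 \otimes B_0$, and so it vanishes on $\I(A_0,B_0)$.
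\end{proof}

\begin{proposition}\label{P:ideal}
Let $J$ be a nuclear ideal in an exact C*-algebra $E$, with quotient map $q \colon E \to E/J$.
Then for every C*-algebra $B$ the map $q \omax \id_B$ restricts to a $*$-isomorphism from $\I(E,B)$ onto $\I(E/J, B)$.
\end{proposition}

\begin{proof}
By (F2) and (F3) the rows of the commutative diagram
\[
\begin{tikzcd}
0 \arrow[r] & J \omax B \arrow[r] \arrow[d, "\mu_J"] & E \omax B \arrow[r, "q_{\max}"] \arrow[d, "\mu_E"] & (E/J) \omax B \arrow[r] \arrow[d, "\mu_{E/J}"] & 0 \\
0 \arrow[r] & J \otimes B \arrow[r] & E \otimes B \arrow[r, "q_{\min}"] & (E/J) \otimes B \arrow[r] & 0
\end{tikzcd}
\]
are exact.
The map $\mu_J$ is a $*$-isomorphism since $J$ is nuclear.
Commutativity shows that $q_{\max}$ takes $\I(E,B) = \ker \mu_E$ into $\I(E/J,B) = \ker \mu_{E/J}$.

Suppose that $x \in \ker \mu_E$ and $q_{\max}(x) = 0$.
Then $x \in J \omax B$ and $\mu_J(x) = 0$, and hence $x = 0$.

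Now let $y \in \ker \mu_{E/J}$ and choose $x \in E \omax B$ with $q_{\max}(x) = y$.
Then $q_{\min}(\mu_E(x)) = 0$, so that $\mu_E(x) \in J \otimes B$.
The element $x - \mu_J^{-1}(\mu_E(x))$ lies in $\ker \mu_E$ and is mapped to $y$.
\end{proof}

\section{Subalgebras of the CAR algebra}\label{S:car}

\subsection{Subquotients}

We need the following theorem of Kirchberg; see also \cite{Was94}.

\begin{theorem}\label{T:kir}\cite{Kir95}
Every separable exact C*-algebra is $*$-isomorphic to $E/J$ for a C*-subalgebra $E$ of $\car$ and an AF ideal $J$ of $E$.
\end{theorem}

\begin{corollary}\label{C:cover}
Let $R$ be a separable unital exact C*-algebra.
\begin{enumerate}
\item There is a unital C*-subalgebra $E$ of $\car$ with a nuclear ideal $J$ such that $E/J \simeq R$.
\item There is a unital RFD C*-subalgebra $E'$ of an AF algebra with a nuclear ideal $J'$ such that $E'/J' \simeq R$.
\end{enumerate}
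\end{corollary}

\begin{proof}
(i) Take $E_0$ and $J_0$ as in Theorem~\ref{T:kir}.
If $1 \in E_0$, then we are done.
Otherwise set $E := E_0 + \bC 1$.
As $R$ is unital we have $E/J_0 \simeq R \oplus \bC$, and we let $J$ be the preimage of $0 \oplus \bC$.
It is nuclear by (F4).

(ii) Let $M_2 \subseteq M_4 \subseteq \cdots$ be the standard subalgebras of $\car$ and set
\[
T := \Big\{ (x_n) \in \prod_n M_{2^n} \mid (x_n) \text{ converges in } \car \Big\}.
\]
The sequences that are constant from the $m$-th term on form a finite-dimensional C*-subalgebra, and the union of these over $m$ is dense in $T$.
Hence $T$ is AF, and it is clearly RFD.
The limit map $\ell \colon T \to \car$ is a surjective $*$-homomorphism with kernel $\bigoplus_n M_{2^n}$.
Then $E' := \ell^{-1}(E)$ and $J' := \ell^{-1}(J)$ have the required properties by (F4).
\end{proof}

\subsection{Simple subalgebras}

The next construction is of the type used by Goodearl \cite{Goo92} and by Dadarlat \cite{Dad00}, who obtained simple non-nuclear subalgebras of AF algebras.

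\begin{proposition}\label{P:simple}
Every unital C*-subalgebra $E$ of $\car$ is $*$-isomorphic to a retract of a simple unital C*-subalgebra of $\car$ with a unique tracial state.
\end{proposition}

\begin{proof}
Set $A_1 := E$ and $B_1 := \car$, and define recursively
\[
A_{n+1} := M_2(A_n \otimes B_n) \subseteq B_{n+1} := M_2(B_n \otimes B_n).
\]
Every $B_n$ is $*$-isomorphic to $\car$, and we write $\tau_n$ for its tracial state.
The unital embeddings
\[
\varphi_n \colon B_n \to B_{n+1}; \ x \mapsto \begin{pmatrix} x \otimes 1 & 0 \\ 0 & 1 \otimes x \end{pmatrix}
\]
satisfy $\varphi_n(A_n) \subseteq A_{n+1}$.
Let $A \subseteq B$ be the two inductive limits.
The C*-algebra $B$ is AF, and each $\varphi_n$ induces the identity on $K_0(\car) = \bZ[1/2]$ since it is unital.
Hence $B \simeq \car$ by Elliott's classification of AF algebras.

\smallskip
\noindent
{\it Simplicity.}
A non-zero ideal of $A$ contains a non-zero $x \in A_n$ for some $n$.
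By multiplying $\varphi_n(x)$ with scalar matrix units, we see that the ideal contains $1_{M_2} \otimes 1 \otimes x$.
This is a non-zero element of the simple unital C*-subalgebra $1_{M_2} \otimes 1 \otimes B_n$ of $A_{n+1}$.
So the ideal contains the unit.

\smallskip
\noindent
{\it Uniqueness of the trace.}
Let $\sigma$ be a tracial state on $A$ and let $\sigma_n$ be its restriction to $A_n$.
Identify $A_{n+1}$ with $A_n \otimes M_2(B_n)$.
For $a \geq 0$ in $A_n$ the functional $\sigma_{n+1}(a \otimes \cdot\,)$ is a multiple of the unique tracial state on $M_2(B_n)$.
Thus $\sigma_{n+1}$ is the product of that trace with the tracial state $\sigma_n' := \sigma_{n+1}(\,\cdot \otimes 1)$ on $A_n$.
It follows that $\sigma_n = \sigma_{n+1} \circ \varphi_n = \frac{1}{2}(\sigma_n' + \tau_n|_{A_n})$, and therefore
\[
\| \sigma_n - \tau_n|_{A_n} \| = \tfrac{1}{2} \| \sigma_n' - \tau_n|_{A_n} \| \leq \tfrac{1}{2} \| \sigma_{n+1} - \tau_{n+1}|_{A_{n+1}} \|.
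\]
All these norms are at most $2$, so by iteration they vanish.
Hence $\sigma$ is the restriction of the trace of $B$.

\smallskip
\noindent
{\it The retraction.}
The unital completely positive maps
\[
\psi_n \colon A_{n+1} \to A_n; \ [y_{ij}] \mapsto (\id \otimes \tau_n)(y_{11})
\]
satisfy $\psi_n \circ \varphi_n = \id$ on $A_n$.
So the maps $\psi_1 \circ \cdots \circ \psi_{n} \colon A_{n+1} \to E$ are compatible with the inductive system.
They define a unital completely positive map $A \to E$ that is the identity on $A_1 = E$.
\end{proof}

We can now transfer kernels from exact C*-algebras to quasidiagonal ones.

\begin{theorem}\label{T:transfer}
Let $R$ be a separable unital exact C*-algebra.
Then there is a simple unital C*-subalgebra $A$ of $\car$ with a unique tracial state such that:
\begin{enumerate}
\item $\I(R,B)$ embeds in $\I(A,B)$ for every C*-algebra $B$; and
\item $\I(R,R)$ embeds in $\I(A,A)$.
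\end{enumerate}
There is also a unital RFD C*-subalgebra of an AF algebra with these two properties.
\end{theorem}

\begin{proof}
Take $E$ from Corollary~\ref{C:cover}, and let $A$ be given by Proposition~\ref{P:simple} for this $E$.
Since $E$ is exact, Proposition~\ref{P:ideal} and Lemma~\ref{L:retract} give
\[
\I(R,B) \simeq \I(E,B) \hookrightarrow \I(A,B),
\]
which is item (i).
Applying it twice gives $\I(R,R) \hookrightarrow \I(A,R) \simeq \I(R,A) \hookrightarrow \I(A,A)$.
For the last statement take $E'$ from Corollary~\ref{C:cover}.
It is exact, so $\I(R,B) \simeq \I(E',B)$ for every $B$ by Proposition~\ref{P:ideal}, and item (ii) follows as before.
\end{proof}

\section{Kazhdan projections}\label{S:kazhdan}

\subsection{Crossed products inside the kernel}

Let $G$ act on a unital C*-algebra $C$.
We write $u_g$ for the canonical unitaries in the full crossed product $C \rtimes G$, and $\la_g$ for those in $C \rtimes_r G$ and in $\ca_r(G)$.
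Recall Fell's absorption principle \cite[Proposition 4.1.7]{BO08}: if $(\pi, v)$ is a covariant representation on $H$, then $(\pi \otimes 1, v \otimes \la)$ on $H \otimes \ell^2(G)$ is unitarily equivalent to a regular covariant representation.
In particular it defines a representation of $C \rtimes_r G$, and $v \otimes \la$ is a multiple of $\la$.

The following lemma is known, see \cite[Chapter 8]{Pis03} for groups and \cite{AEK13} for Fell bundles.
We give the short argument.

\begin{lemma}\label{L:diag}
The $*$-homomorphism
\[
\delta \colon C \rtimes G \to (C \rtimes_r G) \omax \ca_r(G); \ c u_g \mapsto c \la_g \otimes \la_g
\]
is injective.
\end{lemma}

\begin{proof}
The map exists by the universal property of $C \rtimes G$.
Let $(\pi,v)$ be a covariant representation on $H$ whose integrated form is faithful on $C \rtimes G$, and let $\rho$ be the right regular representation of $G$.
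The representation $(\pi \otimes 1, v \otimes \la)$ of $C \rtimes_r G$ commutes with the representation $1 \otimes \rho$ of $\ca_r(G)$.
Together they define a representation $\Theta$ of the maximal tensor product with
\[
\Theta(\delta(c u_g)) = \pi(c) v_g \otimes \la_g \rho_g.
\]
The subspace $H \otimes \delta_e$ reduces $\Theta \circ \delta$, and the restriction to it is the integrated form of $(\pi, v)$.
\end{proof}

If $N$ has property (T), then there is a projection $p_N \in \ca(N)$ whose image in every unitary representation is the projection onto the $N$-invariant vectors \cite{AW81}.
It is called the \emph{Kazhdan projection}.
The case $C = \bC$ and $N = G$ of the next proposition is the observation of Skandalis \cite{Ska88} mentioned in the introduction.

\begin{proposition}\label{P:corner}
Let $N$ be an infinite normal subgroup of $G$ with property \textup{(T)}, and let $Q := G/N$ act on a unital C*-algebra $C$.
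Let $G$ act on $C$ through $Q$.
Then $C \rtimes Q$ embeds in $\I(C \rtimes_r G, \ca_r(G))$.
\end{proposition}

\begin{proof}
Let $p$ be the image of $p_N$ in $C \rtimes G$.
In a covariant representation $(\pi,v)$, the space of $N$-invariant vectors is invariant under $v(G)$ because $N$ is normal, and under $\pi(C)$ because $N$ acts trivially on $C$.
So $p$ is central.
The representations of $(C \rtimes G)p$ correspond to the covariant representations in which $N$ acts trivially, that is, to the covariant representations of $(C,Q)$.
Hence $(C \rtimes G) p \simeq C \rtimes Q$.

By Lemma~\ref{L:diag} it remains to check that $\delta(p)$ vanishes in the minimal tensor product.
Represent $C \rtimes_r G$ faithfully on $K$, so that the minimal tensor product acts faithfully on $K \otimes \ell^2(G)$.
There $g \mapsto \la_g \otimes \la_g$ is a multiple of the regular representation of $G$.
It has no non-zero $N$-invariant vectors, as $N$ is infinite.
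\end{proof}

\begin{corollary}\label{C:corner}
In the setting of Proposition~\ref{P:corner}, suppose that $G$ is countable and exact and that $C$ is separable and exact.
Then
\[
R := (C \rtimes_r G) \oplus \ca_r(G)
\]
is a separable unital exact C*-algebra, and $C \rtimes Q$ embeds in $\I(R,R)$.
\end{corollary}

\begin{proof}
Exactness follows from (F4).
The two summands are retracts of $R$, so Lemma~\ref{L:retract} embeds $\I(C \rtimes_r G, \ca_r(G))$ in $\I(R,R)$.
\end{proof}

\subsection{The counterexample}

Let $\Gamma := \SL_3(\bZ)$.
This group has property (T) \cite{BHV08}, and it is exact because it is linear \cite{GHW05}.
We set
\begin{equation}\label{Eq:R0}
R_0 := (\Ot \otimes \ca_r(\Gamma)) \oplus \ca_r(\Gamma).
\end{equation}

\begin{theorem}\label{T:main}
Let $A$ be either of the two C*-algebras that Theorem~\ref{T:transfer} provides for $R_0$.
Then $A$ is quasidiagonal and $A \omax A$ contains a copy of $\Ot$.
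In particular $A \omax A$ is neither finite nor quasidiagonal.
\end{theorem}

\begin{proof}
The C*-algebra $A$ is quasidiagonal, being a subalgebra of an AF algebra.
Apply Corollary~\ref{C:corner} with $C = \Ot$ and $N = G = \Gamma$, so that $Q$ is trivial and $R = R_0$.
Together with Theorem~\ref{T:transfer} this gives
\[
\Ot \hookrightarrow \I(R_0,R_0) \hookrightarrow \I(A,A) \subseteq A \omax A.
\]
Hence $A \omax A$ is not finite, and by (F5) it is not quasidiagonal.
\end{proof}

\section{Full crossed products}\label{S:rips}

\subsection{An exact Rips construction}

We recall some terminology from \cite{Osi10}.
Let $G_0$ be hyperbolic relative to a subgroup $S$.
An element of $G_0$ is \emph{hyperbolic} if it is not conjugate into $S$.
Each hyperbolic element $f$ of infinite order lies in a unique maximal virtually cyclic subgroup $E(f)$.
Two elements of infinite order are \emph{commensurable} if they have conjugate non-zero powers.
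A subgroup is \emph{suitable} if it contains two non-commensurable hyperbolic elements $f_1, f_2$ of infinite order with $E(f_1) \cap E(f_2) = \{e\}$.
In particular a suitable subgroup is infinite.
We write $\ncl{X}$ for the normal closure of $X$.

We use the following theorem of Osin.
The form of the added relators comes from its proof, and it is this version that is used in \cite{BeO08}.

\begin{theorem}\label{T:osin}\cite[Theorem 2.4]{Osi10}
Let $G_0$ be hyperbolic relative to $S$, let $H$ be a suitable subgroup, and let $t_1, \dots, t_m \in G_0$.
Then there are $w_1, \dots, w_m \in H$ such that the quotient map
\[
\eta \colon G_0 \to G := G_0/\ncl{t_1 w_1, \dots, t_m w_m}
\]
is injective on $S$, the group $G$ is hyperbolic relative to $\eta(S)$, and $\eta(H)$ is a suitable subgroup of $G$.
\end{theorem}

We also use three permanence properties of exact groups.
Subgroups of exact groups are exact.
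HNN extensions of countable exact groups are exact \cite{Gue02}.
A finitely generated group that is hyperbolic relative to an exact subgroup is exact \cite{Oza06}.

\begin{proposition}\label{P:rips}
For every countable group $Q$ there are a countable exact group $G$ and an infinite normal subgroup $N$ of $G$ with property \textup{(T)} such that $G/N \simeq Q$.
\end{proposition}

\begin{proof}
If the statement holds for a group, then it holds for each of its subgroups, by taking preimages in $G$.
Every countable group embeds in a two-generator group.
So we may assume that $Q = F/M$, where $F$ is the free group on $x$ and $y$.

\smallskip
\noindent
{\it Step 1: reduction to finitely many relations.}
The group $M$ is free on a family $(m_i)_{i \in I}$ with $I \subseteq \bN$.
In the free group $L := F \ast \langle a \rangle$ the elements $x^i a x^{-i}$ for $i \in I$ also form a free family.
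We may therefore form the HNN extension
\[
S := \langle L, t \mid t m_i t^{-1} = x^i a x^{-i}, \ i \in I \rangle.
\]
It is generated by $X := \{x,y,a,t\}$.
It is torsion-free and exact, since $L$ is.
Setting $a = t = e$ in the presentation gives
\begin{equation}\label{Eq:SQ}
S/\ncl{a,t} \simeq F/M = Q.
\end{equation}

\smallskip
\noindent
{\it Step 2: a suitable subgroup.}
Let $H$ be an infinite torsion-free hyperbolic group with property (T), for example a torsion-free cocompact lattice in $\operatorname{Sp}(2,1)$, and let $Y$ be a finite generating set for $H$.
The group $G_0 := S \ast H$ is torsion-free and hyperbolic relative to $S$.
Since $H$ is a non-elementary hyperbolic group, it contains non-trivial elements $f_1, f_2$ that are not commensurable in $H$.
By applying the retraction $G_0 \to H$ that kills $S$, we see that they are hyperbolic and that they are not commensurable in $G_0$.
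The groups $E(f_1)$ and $E(f_2)$ are infinite cyclic, as $G_0$ is torsion-free.
If they had a non-trivial intersection, then $f_1$ and $f_2$ would have a common non-zero power.
Hence $H$ is suitable.

\smallskip
\noindent
{\it Step 3: the quotient.}
Apply Theorem~\ref{T:osin} to the finite set
\[
\{t_1, \dots, t_m\} := \{a, t\} \cup \{ s h s^{-1}, \, s^{-1} h s \mid s \in X, h \in Y \},
\]
and set $N := \eta(H)$.
The group $G$ is finitely generated and hyperbolic relative to $\eta(S) \simeq S$, so it is exact.
The group $N$ is infinite because it is suitable, and it has property (T) because it is a quotient of $H$.
Since $\eta(t_j) = \eta(w_j)^{-1} \in N$ for every $j$, each element of $\eta(X)$ normalises $N$.
Thus $N$ is normal in $G$.
Finally all the $w_j$ lie in $H$, so
\[
G/N \simeq G_0/\ncl{H, t_1, \dots, t_m} \simeq S/\ncl{a,t} \simeq Q
\]
by \eqref{Eq:SQ}.
\end{proof}

\subsection{The embedding theorem}

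\begin{theorem}\label{T:crossed}
Let $Q$ be a countable group that acts on a separable exact C*-algebra $C$.
Then $C \rtimes Q$ embeds in $\I(A,A) \subseteq A \omax A$ for some simple unital C*-subalgebra $A$ of $\car$ with a unique tracial state.
The same holds for some unital RFD C*-subalgebra of an AF algebra.
\end{theorem}

\begin{proof}
The full crossed product of $C$ is an ideal in the full crossed product of its unitisation, so we may assume that $C$ is unital.
Write $Q = G/N$ as in Proposition~\ref{P:rips}.
By Corollary~\ref{C:corner} there is a separable unital exact C*-algebra $R$ such that $C \rtimes Q$ embeds in $\I(R,R)$.
Now apply item (ii) of Theorem~\ref{T:transfer}.
\end{proof}

\section{Beyond exact factors}\label{S:beyond}

Item (i) of Theorem~\ref{T:transfer} places no restriction on the second factor.
This allows us to decide, for a fixed $B$, whether some subalgebra of $\car$ makes the maximal tensor product infinite.

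\begin{lemma}\label{L:proj}
Let $R$ and $B$ be C*-algebras.
If $\I(R,B)$ contains a non-zero projection, then $\I(\Ot \otimes R, B)$ contains a copy of $\Ot$.
\end{lemma}

\begin{proof}
As $\Ot$ is nuclear we have $(\Ot \otimes R) \omax B = \Ot \otimes (R \omax B)$.
Under this identification, the map onto the minimal tensor product is the tensor product of $\id_{\Ot}$ with $R \omax B \to R \otimes B$.
So for a non-zero projection $p \in \I(R,B)$ the C*-algebra $\Ot \otimes p$ lies in its kernel.
\end{proof}

\begin{theorem}\label{T:criterion}
For a unital stably finite C*-algebra $B$ the following are equivalent:
\begin{enumerate}
\item $A \omax B$ is finite for every unital C*-subalgebra $A$ of $\car$.
\item $A \omax B$ contains no copy of $\Ot$, for every simple unital C*-subalgebra $A$ of $\car$ with a unique tracial state.
\item $\I(R,B)$ has no non-zero projections, for every separable exact C*-algebra $R$.
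\end{enumerate}
\end{theorem}

\begin{proof}
\noindent
[(i) $\Rightarrow$ (ii)].
A finite C*-algebra contains no copy of $\Ot$.

\smallskip
\noindent
[(ii) $\Rightarrow$ (iii)].
Suppose that $\I(R,B)$ contains a non-zero projection.
By (F2) this remains so when $R$ is replaced by its unitisation, so we may assume that $R$ is unital.
Let $A$ be the simple C*-algebra that Theorem~\ref{T:transfer} provides for $\Ot \otimes R$.
Then $\Ot$ embeds in $\I(A,B)$ by Lemma~\ref{L:proj}, and so item (ii) fails.

\smallskip
\noindent
[(iii) $\Rightarrow$ (i)].
The C*-algebra $\car \otimes B$ is an inductive limit of the finite C*-algebras $M_{2^n}(B)$, so it is finite.
Hence so is its unital subalgebra $A \otimes B$.
If $v \in A \omax B$ is an isometry, then $1 - vv^*$ is therefore a projection in $\I(A,B)$.
It is zero by item (iii), since $A$ is separable and exact.
\end{proof}

For von Neumann algebras a single $A$ suffices.
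We use Wassermann's dichotomy \cite[Section 1]{Was76}: a nuclear von Neumann algebra is a finite direct sum of matrix algebras over abelian von Neumann algebras, and a non-nuclear one contains a C*-subalgebra that is $*$-isomorphic to $\prod_n M_n$.

\begin{corollary}\label{C:vn}
Let $A$ be as in Theorem~\ref{T:main}.
For a von Neumann algebra $M$ the following are equivalent:
\begin{enumerate}
\item $M$ is nuclear as a C*-algebra.
\item $A \omax M$ is quasidiagonal.
\item $A \omax M$ is finite.
\end{enumerate}
\end{corollary}

\begin{proof}
\noindent
[(i) $\Rightarrow$ (ii) $\Rightarrow$ (iii)].
A nuclear von Neumann algebra is RFD and satisfies $A \omax M = A \otimes M$.
So both implications follow from (F5).

\smallskip
\noindent
[(iii) $\Rightarrow$ (i)].
Suppose that $M$ is not nuclear.
Then it contains a copy of $P := \prod_n M_n$, and this copy is a retract since $P$ is injective.

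We claim that $\I(\ca_r(\Gamma), P)$ contains a non-zero projection.
For a prime $k$ let $n_k$ be the order of $\SL_3(\bZ/k\bZ)$.
Define a unitary representation $\pi$ of $\Gamma$ in $P$ by using the regular representation of $\SL_3(\bZ/k\bZ)$ in the coordinate $n_k$, and the trivial representation in the remaining coordinates.
Let $\tau$ be a limit of the normalised traces of the coordinates $n_k$ along a free ultrafilter.
Then $\tau(\pi(g)) = 0$ for all $g \neq e$.

On $L^2(P,\tau)$ the left action of $P$ commutes with the unitary representation $\rho$ of $\Gamma$ given by $\rho_g \widehat{z} := \widehat{z \pi(g)^*}$.
The vector $\widehat{1}$ is cyclic for $P$ and hence separating for $\rho(\Gamma)''$.
Its vector state vanishes on $\rho_g$ for $g \neq e$, and so $\rho$ extends to $\ca_r(\Gamma)$.
We obtain a representation of $\ca_r(\Gamma) \omax P$ in which $\widehat{1}$ is fixed by all the unitaries $\la_g \otimes \pi(g)$.
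Thus the image of the Kazhdan projection $p_\Gamma$ under $g \mapsto \la_g \otimes \pi(g)$ is non-zero in the maximal tensor product.
It is zero in the minimal tensor product by Fell's absorption principle, which proves the claim.

By Lemma~\ref{L:proj}, Lemma~\ref{L:retract} and Theorem~\ref{T:transfer}, with $R_0$ as in \eqref{Eq:R0}, we conclude that
\[
\Ot \hookrightarrow \I(\Ot \otimes \ca_r(\Gamma), P) \hookrightarrow \I(R_0, M) \hookrightarrow \I(A,M).
\]
Hence $A \omax M$ is not finite.
\end{proof}

\end{document}
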